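# Multiple ergodic averages along return times for every exponent a < 1, and Szemerédi's theorem with N^ε random differences

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Fix $a\in(0,1)$. We consider two random sets $R=\{a_1<a_2<\cdots\}\subset\mathbb N$.

* **Return times.** $R=\{n: 0<b^ny \bmod 1<n^{-a}\}$, where $b\ge2$ is an integer and $y$ is uniform in $[0,1]$.
* **Independent model.** Each $n$ lies in $R$ independently with probability $n^{-a}$.

### Previous results

Donoso, Mondal and Saavedra-Araya [DMS, Theorem B] proved that, for return times with $a<1/2$, almost surely the averages $\frac1N\sum_{n\le N}T_1^{a_n}f_1\cdot T_2^{a_n}f_2$ converge in $L^2$ for all commuting $T_1,T_2$. The convergence is pointwise for powers of one transformation. They deduced that sets of positive upper density contain three-term progressions with difference in $R$, and asked whether these results extend to all $a<1$.

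The independent model with $a<1/2$ is due to Frantzikinakis, Lesigne and Wierdl [FLW1]. The problem list [Fr] records that for $a>1/2$ mean convergence is unknown even when $T_2=T_1^2$ and $T_1$ is weakly mixing.

In the finite version, $D\subset[N]$ contains each element independently with probability $q$. One asks that every dense subset of $[N]$ contain a $k$-term progression with difference in $D$. After work in [Ch, FLW1, FLW2], the best sufficient conditions I know of are:

* $q\ge N^{-2/k+o(1)}$, by Briët, Dvir and Gopi [BDG] for even $k$ and Briët and Castro-Silva [BC] for odd $k$;
* $q\ge CN^{-c/\log\log k}$, by Dahia [Da], which is better for large $k$.

Even for $k=3$, these require about $N^{1/3}$ differences.

### New results

**Theorem 1.** *Let $a\in(0,1)$. In either model the following holds almost surely. For every probability-preserving system $(X,\mu,T)$, every $k\ge1$, all integers $c_1,\dots,c_k$ (nonnegative if $T$ is not invertible) and all $f_1,\dots,f_k\in L^\infty(\mu)$,*
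$$\lim_{N\to\infty}\frac1N\sum_{n\le N}\prod_{i=1}^kT^{c_ia_n}f_i=\lim_{N\to\infty}\frac1N\sum_{n\le N}\prod_{i=1}^kT^{c_in}f_i\qquad\text{in }L^2(\mu).$$
*Consequently, every set of positive upper density contains arbitrarily long arithmetic progressions with difference in $R$.*

**Theorem 2.** *Fix $k\ge3$ and $\varepsilon,\delta>0$, and let $q\ge N^{-1+\varepsilon}$. With probability tending to $1$, every $A\subset[N]$ with $|A|\ge\delta N$ contains a $k$-term progression with difference in $D$.*

Both rest on a deterministic theorem. Write $\mathbb Z_p=\mathbb Z/p\mathbb Z$. For $\mathbf f=(f_1,\dots,f_k)$ put
$$\Lambda_{\mathbf f}(d)=\mathbb E_{x\in\mathbb Z_p}\prod_{i}f_i(x+c_id).$$
The Gowers norms of a real function are given by $\|f\|_{U^s}^{2^s}=\mathbb E_{x\in\mathbb Z_p,\,h\in\mathbb Z_p^s}\prod_{v\in\{0,1\}^s}f(x+v\cdot h)$. They increase with $s$.

**Theorem 3.** *Given distinct integers $c_1,\dots,c_k$ and $\varepsilon,\delta>0$, there are $s\ge2$ and $\eta>0$ such that the following holds for all large primes $p$. Let $\nu$ be a probability measure on $\mathbb Z_p$ with $|\hat\nu(\xi)|\le p^{-\varepsilon}$ for all $\xi\neq0$. If $f_1,\dots,f_k:\mathbb Z_p\to[-1,1]$ and $\min_i\|f_i\|_{U^s}\le\eta$, then*
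$$\sum_d\nu(d)\,|\Lambda_{\mathbf f}(d)|\le\delta .$$

**Scope.** Theorem 1 answers the question of [DMS] for their combinatorial corollary and for mean convergence with powers of one transformation, and it allows any number of functions. I do not prove pointwise convergence, or convergence for general commuting transformations, when $a\ge1/2$. Theorem 2 shows that the threshold is $N^{-1+o(1)}$ for every $k$. It does not reach the conjecture of [FLW2] that $qN/\log N\to\infty$ suffices.

### Method

A counterexample to Theorem 3 gives a limiting system in which translates along $d\sim\nu$ are dependent. An extremal argument finds a factor whose translates form a matroid. A dependence along $d$ bounds the rank of all translates along $m_1d_1+\dots+m_td_t$, for independent $d_i\sim\nu$. But $d_1+\dots+d_t$ is asymptotically uniform for large fixed $t$, so its multiples give infinite rank.

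Several ingredients adapt known ideas:

* Closed factors correspond to the relatively weakly mixing extensions of Furstenberg [Fu] and Zimmer.
* Cubes and dual functions come from Gowers and Host–Kra [HK].
* The limit object is an exchangeable array in the spirit of Aldous and Hoover.
* The extremal choice resembles Austin's sated extensions, and the matroid resembles that of a minimal type in model theory.
* Approaching random differences through nilsequences was proposed by Frantzikinakis. Briët and Green [BG] showed that approximation by nilsequences uniformly in $d$ can fail. We need it only in $L^1(\nu)$.

## 2. A group and its actions

In Sections 2–4, fix $t\ge1$, primes $p_j\to\infty$, and probability measures $\nu_j$ on $\mathbb Z_{p_j}$ with rational weights such that
$$\|\nu_j^{*t}-\mathrm{unif}\|_{\ell^1}\to0.\tag{1}$$
Choose a finite set $S_j$ with two maps to $\mathbb Z_{p_j}$ that push its uniform measure to $\nu_j$ and to the uniform measure, respectively. Give $\Omega_j=S_j^{\mathbb N}$ the product measure.

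Let $\tilde\Gamma$ be the additive group of sequences $\gamma=(\gamma_j)$ of maps $\Omega_j\to\mathbb Z_{p_j}$ that depend only on the first $r$ coordinates, for some $r$ independent of $j$. We then say that $\gamma$ has *level $r$*. We identify $\gamma$ and $\gamma'$ if $\mathbb P(\gamma_j\ne\gamma_j')\to0$. Applying our two maps to the $i$th coordinate defines elements $d_i$ (with laws $\nu_j$) and $h_i$ (uniform).

Let $\tilde H$ be the group of sequences $\alpha=(\alpha_j)$ such that, for some $r$, each $\alpha_j:\Omega_j\to\Omega_j$ is a permutation of $S_j^r$ times the identity. Again we say that $\alpha$ has level $r$. This group acts on $\tilde\Gamma$ by $\alpha\gamma=\gamma\circ\alpha^{-1}$. It contains the finitely supported permutations $\pi$ of the coordinates, with $\pi d_i=d_{\pi(i)}$ and $\pi h_i=h_{\pi(i)}$. Let $\tilde H_r$ be the subgroup that leaves the first $r$ coordinates unchanged.

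Call $\gamma$ *$r$-generic* if the law of $(\omega_1,\dots,\omega_r,\gamma_j(\omega))$ is within $o(1)$ of uniform on $S_j^r\times\mathbb Z_{p_j}$ in total variation. The following are $r$-generic:

* $h_i$, for $i>r$;
* $d_{i_1}+\dots+d_{i_t}$, for distinct indices greater than $r$, by (1);
* $c\gamma+\beta$, if $\gamma$ is $r$-generic, $c$ is a nonzero integer and $\beta$ has level $r$.

The group $\tilde H_r$ is transitive on $r$-generic elements. Indeed, let $\gamma,\gamma'$ be two of them, of level $r'>r$. Partition $S_j^{r'}$ by the value of $(\omega_1,\dots,\omega_r,\gamma_j)$, and likewise for $\gamma'_j$. The sizes of corresponding cells differ in total by $o(|S_j|^{r'})$. Match them as far as possible, and complete to a permutation preserving the first $r$ coordinates.

By closing up countably many times, choose countable subgroups $\Gamma\le\tilde\Gamma$ and $H\le\tilde H$ such that:

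* $\Gamma$ is $H$-invariant and contains all $d_i$ and $h_i$;
* $H$ contains the finitely supported coordinate permutations;
* for each $r\geq 0$, $H_r=H\cap\tilde H_r$ is transitive on the $r$-generic elements of $\Gamma$.

Put $G=\Gamma\rtimes H$. Consider a measure-preserving action of $G$ on a standard probability space $X$. All functions are real. Write $T^\gamma$ for the action of $\gamma$ on functions, so that $\alpha T^\gamma\alpha^{-1}=T^{\alpha\gamma}$. Let $\mathcal L_r$ be the algebra of bounded $H_r$-invariant functions. These algebras increase with $r$, and group elements of level $r$ preserve $\mathcal L_r$. Functions in $\bigcup_r\mathcal L_r$ are called *local*.

In Sections 2–5, a **system** is such an action in which the local functions are dense in $L^2$. Ergodicity refers to the whole group $G$. A **factor** is a $G$-invariant sub-σ-algebra $Y$. The conditional expectation $E_Y$ commutes with $G$, so it preserves each $\mathcal L_r$.

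The relatively independent square $X\times_YX$ is again a system, because tensor products of local functions are local. On it, $\int F\otimes F=\|E_YF\|_2^2$.

Let $P$ denote conditional expectation onto the $\Gamma$-invariant functions. It commutes with $G$.

**Lemma 4.** *Let $f,g\in\mathcal L_r$. Suppose that $\gamma$ is $r$-generic, or that $\gamma=cd_i$ with $c\ne0$ and $i>r$. Then $\langle f,T^\gamma g\rangle=\langle f,Pg\rangle$.*

*Proof.* By transitivity, $\langle f,T^\gamma g\rangle$ is the same for all $r$-generic $\gamma$. Hence $T^{h_i}$ converges weakly to an operator $Q$. For $\beta\in\Gamma$, the element $\beta+h_i$ is $r$-generic for large $i$, so $T^\beta Q=Q$. Thus $Q=PQ=P$, which proves the first case.

By permuting coordinates, $\langle f,T^{cd_i}g\rangle$ is independent of $i>r$. So $T^{cd_i}$ converges weakly to an operator $V$. It is normal, as it lies in the abelian von Neumann algebra generated by $\Gamma$. Taking iterated limits of $T^{c(d_{i_1}+\dots+d_{i_t})}$ and using the first case gives $V^t=P$. Since $VP=PV=P$, the normal operator $V-P$ satisfies $(V-P)^t=0$. Hence $V=P$. ∎

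## 3. Closed factors

A factor $Y$ is **closed** if, for all $f,g\in L^2$,
$$\|E_Y(f\,T^{h_i}g)-E_Yf\cdot T^{h_i}E_Yg\|_1\to0\qquad(i\to\infty).$$
It suffices to check this on a dense set of functions.

**Lemma 5.** *Let $Y$ be closed.*

(a) *Every $\Gamma$-invariant set belongs to $Y$.*

(b) *For $f,g,\gamma$ as in Lemma 4, $E_Y(f\,T^\gamma g)=E_Yf\cdot T^\gamma E_Yg$.*

(c) *If $F_0,\dots,F_n\in\mathcal L_r$ and $\gamma$ is $r$-generic, then $E_Y\prod_{l=0}^nT^{l\gamma}F_l=\prod_{l=0}^nT^{l\gamma}E_YF_l$.*

*Proof.* (a) For bounded invariant $g$, the definition gives $E_Y(g^2)=(E_Yg)^2$. So $g=E_Yg$.

(b) We may assume $E_Yg=0$. Lemma 4 in $X\times_YX$ gives
$$\|E_Y(fT^\gamma g)\|_2^2=\langle f\otimes f,P(g\otimes g)\rangle$$
for every permitted $\gamma$. Taking $\gamma=h_i$ with $i\to\infty$ shows that this number is $0$.

(c) Induct on $n$, for all $r$ simultaneously. The case $n=0$ is trivial. By the induction hypothesis, it suffices to show that the left side vanishes when $E_YF_n=0$.

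On $X\times_YX$ put $u(\gamma)=\prod_{l=1}^nT^{l\gamma}(F_l\otimes F_l)$. By transitivity, the squared norm of the left side equals $\langle F_0\otimes F_0,u(h_i)\rangle$ for every $i>r$. By Bessel's inequality, it is enough to show that the bounded vectors $u(h_i)$, $i>r$, are pairwise orthogonal.

By symmetry, consider $h=h_{r+1}$ and $h'=h_{r+2}$. Apply an element of $H_{r+1}$ taking $h'$ to $h+h'$, and then exchange coordinates $r+1$ and $r+2$. This gives
$$\langle u(h),u(h')\rangle=\langle u(h'),u(h+h')\rangle=\Big\|E_Y\prod_{l=1}^nT^{(l-1)h'}\big(F_l\,T^{lh}F_l\big)\Big\|_2^2 .$$
The functions $F_lT^{lh}F_l$ lie in $\mathcal L_{r+1}$, and the last has conditional expectation zero by (b). The induction hypothesis finishes the proof. ∎

A *cube product* is a function $\prod_{v\in\{0,1\}^s}T^{v\cdot\mathbf h}f_v$, where all $f_v\in\mathcal L_r$ and $\mathbf h=(h_{i_1},\dots,h_{i_s})$ has distinct indices greater than $r$. Given a factor $A$, call a local function $f$ **$A$-uniform** if
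$$E_A\prod_{v\in\{0,1\}^s}T^{v\cdot\mathbf h}f=0\qquad\text{for every }s\ge1.$$
By permutation symmetry, the choice of indices is irrelevant.

**Lemma 6.** *Every factor $A$ lies in a closed factor $\bar A$ such that a local function $f$ is $A$-uniform if and only if $E_{\bar A}f=0$.*

*Proof.* We first show:
$$\text{if some }f_v\text{ is }A\text{-uniform, then }E_A\prod_vT^{v\cdot\mathbf h}f_v=0.\tag{2}$$
Let $[(f_v)]$ be the squared norm of this conditional expectation. It equals $\int\prod_vT^{v\cdot\mathbf h}(f_v\otimes f_v)$ on $X\times_AX$.

Fix $l\le s$ and permute the indices so that $i_l$ is the largest. By Lemma 4, $[(f_v)]=\langle PF_0,PF_1\rangle$, where $F_0,F_1$ are the products over the faces $v_l=0$ and $v_l=1$, with $T^{h_{i_l}}$ omitted. Cauchy–Schwarz bounds this by the geometric mean of the two expressions obtained by duplicating a face. Doing this for each $l$ gives $[(f_v)]^{2^s}\le\prod_v[(f_v,\dots,f_v)]$, which proves (2).

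Define a *dual function* to be a weak $L^2$ limit of a sequence
$$D_n=\phi_n\prod_{v\in\{0,1\}^s\setminus\{0\}}T^{v\cdot\mathbf h^{(n)}}f_v .$$
Here $s\ge0$ and the local functions $f_v$ are fixed, the $\phi_n$ are uniformly bounded and $A$-measurable, and the distinct indices in $\mathbf h^{(n)}$ all tend to infinity.

Dual functions are bounded, include $L^\infty(A)$, and form a $G$-invariant set. They are also closed under products. Indeed, if $D_n\to D$ and $D'_n\to D'$ weakly, then $D_nD'_{m(n)}\to DD'$ weakly when $m(n)$ grows fast enough. This sequence has the required form in dimension $s+s'$, with the unused entries equal to $1$. So the closed span of the dual functions is $L^2(\bar A)$ for a factor $\bar A\supset A$.

By (2), an $A$-uniform function is orthogonal to all dual functions. Conversely, suppose a local $f$ is orthogonal to them. Take $f_v=f$ and $\phi_n=E_A\prod_{v}T^{v\cdot\mathbf h^{(n)}}f$. Then $\langle f,D_n\rangle=\|\phi_n\|_2^2$ is independent of $n$. Passing to a weakly convergent subsequence shows that it is zero, so $f$ is $A$-uniform.

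Finally, let $f,g\in\mathcal L_r$ with $E_{\bar A}g=0$, and let $i>r$. A cube product of $fT^{h_i}g$ is a cube product of one higher dimension having $g$ as an entry. By (2), $fT^{h_i}g$ is $A$-uniform, so $E_{\bar A}(fT^{h_i}g)=0$. Thus $\bar A$ is closed. ∎

**Lemma 7.** *Let $Y$ be closed in a system $X$. Almost every ergodic component $X_z$ is a system in which $Y$ is closed. For each fixed bounded $F$, the function $E_YF$ is also the conditional expectation of $F$ in almost every $X_z$.*

*Proof.* Realize $X$ so that countably many local functions generate its Borel σ-algebra, and take a countably generated version of $Y$. The $G$-invariant σ-algebra $\mathcal J$ lies in $Y$ by Lemma 5(a). So $E_{\mathcal J}((F-E_YF)\phi)=0$ for bounded $Y$-measurable $\phi$. Using countably many $\phi$ proves the last claim.

The $H_r$-invariance of the generators, and the identities of Lemma 5(b) for their products, are countably many almost-everywhere identities. They therefore hold in almost every component. ∎

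## 4. The independence theorem

**Theorem 8.** *Let $Y$ be closed in a system $X$. Let $k\geq1$, let $c_1<\dots<c_k$ be integers, and let $g_1,\dots,g_k\in\mathcal L_0$ satisfy $E_Yg_i=0$. Then*
$$E_Y\prod_{i=1}^kT^{c_id_1}g_i=0 .$$

The case $k=1$ is trivial, and $k=2$ follows from Lemma 5(b). Suppose the theorem fails. Fix the least $k\ge3$ for which it fails in some system, together with the corresponding $c_i$.

### Step 1. A compact set of configurations

A *configuration* $(X,Y,\mathbf f)$ consists of an ergodic system $X$, a closed factor $Y$, and functions $f_1,\dots,f_k\in\mathcal L_0$ with $|f_i|\le1$.

A *term* is a formal expression built from the symbols $f_i$ and rational constants using sums, products, elements of $G$, and a symbol $E$, interpreted as $E_Y$. There are countably many terms. Each is bounded and lies in some $\mathcal L_r$, with the bound and $r$ independent of the configuration. The *law* of a configuration is the joint distribution of all its terms. It is a measure on a fixed compact product of intervals.

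**Claim.** *The set of laws is weakly compact.*

Let $\mu$ be a limit of laws, and let $x_\tau$ be the coordinate indexed by the term $\tau$. Polynomial identities and equalities of joint distributions that hold in every configuration pass to $\mu$. Hence $x_\tau\mapsto x_{g\tau}$, for $g\in G$, defines a measure-preserving action. The coordinates are local and dense in $L^2(\mu)$, so this is a system.

Let $Y$ be the factor generated by the $x_{E\tau}$. The function $x_\tau-x_{E\tau}$ is orthogonal to every product of these generators, so $x_{E\tau}=E_Yx_\tau$. The identities of Lemma 5(b) pass to the limit, so $Y$ is closed.

It remains to prove ergodicity. Let $\pi_n$ exchange coordinates $i$ and $n+i$ for all $i\le n$. In an ergodic system,
$$\int F\cdot T^{h_{2n+1}}\pi_nF'=\int F\int F'\qquad(F,F'\in\mathcal L_r,\ n\ge r).\tag{3}$$
Indeed, the left side is $\langle PF,\pi_nF'\rangle$ by Lemma 4. By permutation symmetry it is independent of $n\ge r$. Any weak limit point $W$ of $\pi_nF'$ is $H$-invariant, since $\pi_n\alpha\pi_n\in H_r$ for fixed $\alpha\in H$ and large $n$. So $PW$ is $G$-invariant and equals $\int F'$. This proves (3).

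For terms, (3) passes to $\mu$. Thus $T^{h_{2n+1}}\pi_n$ converges weakly on $L^2(\mu)$ to the projection onto constants, and $\mu$ is ergodic. This proves the claim.

### Step 2. An extremal configuration

For a configuration put $g_i=f_i-E_Yf_i$. Fix an enumeration $\Phi_1,\Phi_2,\dots$ of the terms that are finite products of the $T^\gamma f_i$. Define
$$\Delta=\Big\|E_Y\prod_iT^{c_id_1}g_i\Big\|_1,\qquad \mathcal E=\sum_i\|g_i\|_2^2,\qquad J=\sum_l2^{-l}\|E_Y\Phi_l\|_2^2 .$$
These are continuous functions of the law.

The function $P(g_3^2)$ is $G$-invariant, hence constant. Lemma 4 therefore gives
$$\|T^{c_2d_1}g_2\cdot T^{c_3d_1}g_3\|_2=\|g_2\|_2\|g_3\|_2.$$
Since $|g_i|\le2$, Cauchy–Schwarz yields
$$\Delta\le2^{k-3}\|g_1\|_2\|g_2\|_2\|g_3\|_2\le2^{k-3}\mathcal E^{3/2}.\tag{4}$$

By Lemma 7 and rescaling, some configuration has $\Delta>0$. Let $\kappa>0$ be its ratio $\Delta/\mathcal E$. Call a configuration *admissible* if $\Delta\ge\kappa\mathcal E>0$. By (4), admissible configurations have $\mathcal E\ge4^{3-k}\kappa^2$. Their laws therefore form a nonempty compact set.

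Call an admissible configuration **extremal** if it minimizes $\mathcal E$ and, subject to this, maximizes $J$. Extremal configurations exist, and extremality depends only on the law.

### Step 3. A dichotomy

**Claim.** *Let $(X,Y,\mathbf f)$ be extremal, and let $M$ be the factor generated by the functions $T^\gamma f_i$. For every closed factor $A\supset Y$, either $M\subset A$, or $M$ and $A$ are conditionally independent over $Y$.*

Consider the configurations $(X,Y,E_A\mathbf f)$ and $(X,A,\mathbf f)$. Mark their quantities by $-$ and $+$, respectively. Then
$$g_i^-=E_Af_i-E_Yf_i,\qquad g_i^+=f_i-E_Af_i .$$
So $g_i=g_i^-+g_i^+$ and $\mathcal E=\mathcal E^-+\mathcal E^+$.

Expand $\prod_iT^{c_id_1}(g_i^-+g_i^+)$. In a mixed product, the minus factors are $A$-measurable, and there are between $1$ and $k-1$ plus factors. By minimality of $k$, its conditional expectation on $A$ vanishes. Hence
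$$\Delta\le\Delta^-+\Delta^+ .$$

If $\mathcal E^-$ and $\mathcal E^+$ were both positive, one of the two configurations would be admissible with smaller $\mathcal E$. So one of them is zero.

If $\mathcal E^+=0$, then $M\subset A$. If $\mathcal E^-=0$, then $(X,A,\mathbf f)$ is admissible with the same $\mathcal E$, so $J^+\le J$. As $A\supset Y$, this forces $E_A\Phi_l=E_Y\Phi_l$ for every $l$. That is the asserted independence.

### Step 4. An array of extremal configurations

Fix an extremal $(X,Y,\mathbf f)$. Let $\theta:G\to G$ be the homomorphism that relabels each coordinate $i$ as $i+t$. On elements of level $r$, it is conjugation by any finitely supported permutation sending $i$ to $i+t$ for $i\le r$. In particular it does map $G$ into $G$.

Let $X'$ be the space $X$ with $g\in G$ acting as $\theta(g)$. We have $\theta(H_r)\subset H_{r+t}$ and $\theta(h_i)=h_{i+t}$. So $X'$ is a system, $Y$ is closed in it, and $\mathcal L_t(X)\subset\mathcal L_0(X')$. Let $\mathcal J$ be the invariant σ-algebra of $X'$. In this step, $T$ and $P$ refer to the original action.

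For $m\in\mathbb Z^t$ put $m\cdot d=\sum_{i\le t}m_id_i$ and $\mathbf f^m=T^{m\cdot d}\mathbf f$. Let $M_m$ be the factor of $X'$ generated by the functions $T^{\theta(\gamma)}f_i^m$. Thus $M_m=T^{m\cdot d}M_0$.

The terms of $(X',Y,\mathbf f^m)$ have the same joint law as those of $(X,Y,\mathbf f)$. Indeed, any finite list of the latter is carried to the corresponding list of the former by $T^{m\cdot d}\pi$, for a permutation $\pi$ as above with $r$ large.

These terms therefore generate an ergodic factor of $X'$. Such a factor is independent of $\mathcal J$, because $E_{\mathcal J}F$ lies in the closed convex hull of the orbit of $F$. With Lemma 7, this shows that almost every ergodic component $X'_z$ satisfies:

**(i)** *For every $m\in\mathbb Z^t$, the configuration $(X'_z,Y,\mathbf f^m)$ is extremal.*

Next, let $F_0,\dots,F_n$ be finite products of functions $T^{\theta(\gamma)}f_i$. For large $r$, they lie in $\mathcal L_r(X)$ and are fixed by the permutation exchanging $i$ and $r+i$ for $i\le t$. This permutation takes $d_1+\dots+d_t$ to an $r$-generic element. So the identity of Lemma 5(c) holds for these functions with $\gamma=d_1+\dots+d_t$. Hence almost every $X'_z$ satisfies:

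**(ii)** *The factors $M_{(l,\dots,l)}$, $l\ge0$, are jointly conditionally independent over $Y$.*

Finally, for $i\ge1$ put
$$u_i=E_Y\prod_{l=1}^kT^{c_ld_i}g_l,\qquad v_i=P(u_i^2).$$
Coordinate permutations permute the $v_i$, and $\Delta>0$. So the infinitely many sets $\{v_i>0\}$ have the same positive measure. Some $t$ of them must intersect in positive measure. By symmetry, $B=\{v_1>0,\dots,v_t>0\}$ has positive measure.

For $i\le t$, the function $v_i$ is $\Gamma$-invariant and lies in $\mathcal L_t(X)$, so it is $\mathcal J$-measurable. Every $\mathcal J$-measurable function is fixed by $T^{h_n}$ for $n>t$, and hence by $P$. Thus $E_{\mathcal J}=E_{\mathcal J}P$, and
$$E_{\mathcal J}\big((T^{m\cdot d}u_i)^2\big)=v_i\qquad(i\le t).$$
Let $e_1,\dots,e_t$ be the standard basis of $\mathbb Z^t$. In almost every component inside $B$, we obtain
$$E_Y\prod_{l=1}^kT^{(m+c_le_i)\cdot d}g_l\ne0\qquad\text{for all }m\in\mathbb Z^t,\ i\le t.$$
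The $l$th factor of this product is $(M_{m+c_le_i}\vee Y)$-measurable and has conditional expectation zero on $Y$. So these components satisfy:

**(iii)** *For all $m$ and $i\le t$, $M_{m+c_ke_i}$ is not conditionally independent of $\bigvee_{l<k}M_{m+c_le_i}$ over $Y$.*

### Step 5. Counting dimensions

Work in one system $X'_z$ satisfying (i)–(iii). For $S\subset\mathbb Z^t$, put $A_S=Y\vee\bigvee_{m\in S}M_m$. Let $\operatorname{cl}(S)$ be the set of $m$ such that $M_m$ lies in every closed factor containing $A_S$. This operator is monotone and idempotent, and $S\subset\operatorname{cl}(S)$. We claim that
$$m\notin\operatorname{cl}(S)\iff M_m\text{ and }A_S\text{ are conditionally independent over }Y.\tag{5}$$

The forward implication follows from (i) and Step 3.

For the converse, choose $i$ such that $g=f_i^m-E_Yf_i^m\ne0$. Cube products of $g$ are $(M_m\vee Y)$-measurable. By the assumed independence, their conditional expectations on $A_S$ equal those on $Y$. These vanish by Lemma 5(b) and induction on the dimension of the cube. So $g$ is $A_S$-uniform, and Lemma 6 gives $E_{\overline{A_S}}\,g=0$. The closed factor $\overline{A_S}$ therefore does not contain $M_m$. This proves (5).

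Suppose $m\notin\operatorname{cl}(S)$ and $m'\notin\operatorname{cl}(S\cup\{m\})$. By (5), the three factors $A_S,M_m,M_{m'}$ are jointly conditionally independent over $Y$. So $m\notin\operatorname{cl}(S\cup\{m'\})$. This is the exchange axiom. Hence $\operatorname{cl}$ defines a matroid on every finite subset of $\mathbb Z^t$.

Put $w=c_k-c_1$, and consider this matroid on the box $\{0,\dots,w^t\}^t$. If a point $m$ of the box has $m_i\ge w$, then (iii) and (5) give
$$m\in\operatorname{cl}\{m-(c_k-c_l)e_i:\ l<k\}.$$
The points on the right lie in the box and have smaller coordinate sum. By induction, $\{0,\dots,w-1\}^t$ spans the box, so the rank is at most $w^t$.

By (ii) and (5), however, the $w^t+1$ diagonal points of the box are independent. This contradiction proves Theorem 8. ∎

## 5. Proof of Theorem 3

Suppose Theorem 3 fails. Then there are primes $p_j\to\infty$, measures $\nu_j$ satisfying the Fourier bound, tuples $\mathbf f_j$, and an index $i_0$ such that
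$$\sum_d\nu_j(d)|\Lambda_{\mathbf f_j}(d)|>\delta,\qquad\|f_{j,i_0}\|_{U^s}\to0\quad\text{for every }s.$$
Fix an integer $t>1/\varepsilon$. By Cauchy–Schwarz and Parseval,
$$\|\nu_j^{*t}-\mathrm{unif}\|_{\ell^1}^2\le\sum_{\xi\ne0}|\hat\nu_j(\xi)|^{2t}\le p_j^{1-2t\varepsilon}\to0.$$
Perturb $\nu_j$ slightly to have rational weights, keeping (1) and the lower bound $\delta$. Construct $G$ as in Section 2.

Choose a representative of each $\gamma\in\Gamma$. For uniform $(x,\omega)\in\mathbb Z_{p_j}\times\Omega_j$, consider the random array
$$\big(f_{j,i}(x+\gamma_j(\omega))\big)_{i\le k,\ \gamma\in\Gamma}.$$
Take a subsequential limit of its law on $[-1,1]^{[k]\times\Gamma}$, with coordinates $x_{i,\gamma}$.

The maps $(x,\omega)\mapsto(x+\beta_j(\omega),\omega)$ and $(x,\omega)\mapsto(x,\alpha_j\omega)$ preserve measure. So the limit is invariant under the action $T^\beta x_{i,\gamma}=x_{i,\gamma+\beta}$, $\alpha x_{i,\gamma}=x_{i,\alpha\gamma}$. The coordinates are local, so this is a system. Put $f_i=x_{i,0}\in\mathcal L_0$.

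Let $A$ be the trivial factor and $Y=\bar A$. The $s$-dimensional cube product of $f_{i_0}$ has integral $\lim_j\|f_{j,i_0}\|_{U^s}^{2^s}=0$. By Lemma 6, $E_Yf_{i_0}=0$.

Put $F=\prod_iT^{c_id_1}f_i$, and expand it using $f_i=E_Yf_i+(f_i-E_Yf_i)$. Every nonzero summand contains at least one factor of the second kind, so Theorem 8 gives $E_YF=0$. By Lemma 5(b),
$$0=\int F\,T^{h_2}F=\lim_j\sum_d\nu_j(d)\Lambda_{\mathbf f_j}(d)^2\ge\delta^2 .$$
This is a contradiction. ∎

## 6. Random differences

We use the inverse theorem of Green, Tao and Ziegler [GTZ].

> Given $s\ge2$ and $\eta>0$, there are $c,C>0$ and finitely many nilmanifolds $\mathcal G/\Sigma$, with $\mathcal G$ connected and simply connected, with the following property. If $f:[N]\to[-1,1]$ has $\|f\|_{U^s[N]}\ge\eta$, then $|\mathbb E_{n\le N}f(n)\overline{F(g^nx)}|\ge c$ for one of these nilmanifolds, some $g\in\mathcal G$ and $x\in\mathcal G/\Sigma$, and some $C$-Lipschitz $F$ with $|F|\le1$.

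**Lemma 9.** *Fix $s\ge2$ and $\eta>0$. For large primes $p$ there is a set $\mathcal N$ of $p^{O_{s,\eta}(1)}$ functions $\mathbb Z_p\to[-1,1]$ such that every $f:\mathbb Z_p\to[-1,1]$ satisfies $\|f-u\|_{U^s}\le\eta$ for some $u\in\mathcal N$.*

*Proof.* We first show that, to any fixed uniform accuracy, the sequences $(F(g^nx))_{n\le p}$ above have a net of size $p^{O(1)}$.

Let $\mathcal G_0=\mathcal G_1=\mathcal G\supset\mathcal G_2\supset\cdots$ be the lower central series. We use two standard facts (see [GT, Appendix A] for the first):

* The sequences $g(n)=g_0g_1^{\binom n1}\cdots g_\ell^{\binom n\ell}$, with $g_i\in\mathcal G_i$ and $\ell$ the step of $\mathcal G$, form a group under pointwise multiplication.
* $\Sigma\cap\mathcal G_i$ is cocompact in $\mathcal G_i$ (Mal'cev).

In particular, $g^nx=g(n)\Sigma$ for such a sequence. Multiply it on the right by $\sigma^{\binom ni}$, where $\sigma\in\Sigma\cap\mathcal G_i$. This preserves $g(n)\Sigma$. Evaluating at $n=0,\dots,i$ shows that it preserves $g_0,\dots,g_{i-1}$ and replaces $g_i$ by $g_i\sigma$. We may thus place $g_0,g_1,\dots$ successively in fixed compact sets.

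In exponential coordinates, $g(n)g'(n)^{-1}$ is a polynomial in $n$ and the two lists of coefficients, and it vanishes when the lists agree. So rounding the coefficients to a grid of mesh $p^{-B}$, for a large constant $B$, moves $g(n)\Sigma$ by $O(1/p)$ for all $n\le p$. By Arzelà–Ascoli, boundedly many $F$ suffice. This gives the net.

Now let $f:\mathbb Z_p\to[-2,2]$ have $\|f\|_{U^s}>\eta$. Split $\mathbb Z_p$ into three nearly equal intervals. One of them, $I$, has $\|f1_I\|_{U^s}>\eta/3$. Since $|I|<p/2$, cubes modulo $p$ in $I$ are integer cubes, so $\|f\|_{U^s(I)}>\eta/3$.

Apply the inverse theorem to $f/2$ on $I$. Pass to the net, take a real or imaginary part with a suitable sign, and extend by zero. We obtain a constant $c'>0$ and a family $\mathcal T$ of $p^{O(1)}$ functions $\mathbb Z_p\to[-1,1]$ such that every such $f$ has $\mathbb E f\psi\ge c'$ for some $\psi\in\mathcal T$.

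Given $f:\mathbb Z_p\to[-1,1]$, start with $u=0$. While $\|f-u\|_{U^s}>\eta$, choose $\psi\in\mathcal T$ with $\mathbb E(f-u)\psi\ge c'$, and replace $u$ by the truncation of $u+c'\psi$ to $[-1,1]$. Each step lowers $\|f-u\|_2^2$ by at least $c'^2$. So there are at most $c'^{-2}$ steps and $p^{O(1)}$ possible outcomes. ∎

**Proposition 10.** *Fix distinct integers $c_1,\dots,c_k$ and $\varepsilon,\delta>0$. Let $p$ be a sufficiently large prime and $K\ge p^\varepsilon$. Let $(\xi_n)_{n\in\mathbb Z_p}$ be $\{0,1\}$-valued random variables with means $\rho_n\le K/p$. Suppose $\mathbb Z_p$ splits into at most $\log^2p$ classes, on each of which the variables are independent. Then, with probability at least $1-p^{-2}$,*
$$\Big|\sum_n(\xi_n-\rho_n)\Lambda_{\mathbf f}(n)\Big|\le\delta K\qquad\text{for all }f_1,\dots,f_k:\mathbb Z_p\to[-1,1].$$

*Proof.* Take $s,\eta$ from Theorem 3 with parameters $\varepsilon/5$ and $\delta/(8k)$, and take $\mathcal N$ from Lemma 9. Put $\zeta(n)=(\xi_n-\rho_n)/K$. For fixed $\phi:\mathbb Z_p\to[-1,1]$, Bernstein's inequality on each class gives
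$$\mathbb P\Big(\Big|\sum_n\zeta(n)\phi(n)\Big|>K^{-1/4}\Big)\le2\log^2p\cdot\exp\Big(-\frac{K^{1/2}}{4\log^4p}\Big).$$
This decays faster than any power of $p$. So, with probability at least $1-p^{-2}$, we have $|\sum\zeta\phi|\le K^{-1/4}$ whenever $\phi$ is the real or imaginary part of a character, or $\phi=\Lambda_{\mathbf u}$ with $\mathbf u\in\mathcal N^k$. Assume this event.

The function $1/p+\zeta$ is nonnegative and has mass $1+O(K^{-1/4})$. Its normalization $\nu$ has nontrivial Fourier coefficients of size $O(K^{-1/4})$, hence at most $p^{-\varepsilon/5}$. Also $|\zeta|\le2\nu+1/p$.

Given $\mathbf f$, choose $u_i\in\mathcal N$ with $\|f_i-u_i\|_{U^s}\le\eta$. By telescoping, $\Lambda_{\mathbf f}-\Lambda_{\mathbf u}$ is twice a sum of $k$ expressions $\Lambda$, each with an entry $(f_i-u_i)/2$. By Theorem 3, the mean of $|\Lambda_{\mathbf f}-\Lambda_{\mathbf u}|$ is at most $\delta/4$ under both $\nu$ and the uniform measure. Therefore
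$$\Big|\sum_n\zeta(n)\Lambda_{\mathbf f}(n)\Big|\le K^{-1/4}+\tfrac34\delta\le\delta.\qquad∎$$

**Proof of Theorem 2.** Take a prime $p\in(kN,2kN]$, $c_i=i-1$, $K=qp$ and $\xi_n=1_D(n)$. Let all $f_i=1_A$. For $n\in[N]$, the number $p\Lambda_{\mathbf f}(n)$ counts the integer progressions in $A$ with difference $n$.

By Varnavides' form of Szemerédi's theorem [V], $A$ contains $\gg_{k,\delta}N^2$ progressions of length $k$. So $\sum_n\rho_n\Lambda_{\mathbf f}(n)\ge cK$ with $c=c(k,\delta)>0$. Proposition 10, with parameters $\varepsilon/2$ and $c/2$, gives $\sum_{n\in D}\Lambda_{\mathbf f}(n)>0$ for all such $A$ simultaneously, with probability at least $1-p^{-2}$. ∎

## 7. Proof of Theorem 1

**Reduction to short-range dependence.** In the independent model put $\xi_n=1_R(n)$ and $\rho_n=n^{-a}$. For return times we truncate digits, following [DMS]. Put
$$\ell_n=\lceil2\log_bn\rceil,\qquad\rho_n=b^{-\ell_n}\lfloor b^{\ell_n}n^{-a}\rfloor,\qquad\xi_n=1_{\{b^ny\bmod1<\rho_n\}}.$$
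Then $0\le n^{-a}-\rho_n\le n^{-2}$. By Borel–Cantelli, almost surely $\xi_n=1_R(n)$ for all large $n$.

The variable $\xi_n$ depends only on the base-$b$ digits of $y$ in positions $n+1,\dots,n+\ell_n$. So the variables with $n\le N$ in any one residue class modulo $\ell_N$ are independent.

**A uniform estimate.** We may assume that the $c_i$ are distinct and nonzero, and that the $f_i$ are real with $|f_i|\le1$. Put $c_0=0$ and $c=\max_i|c_i|$. For each $N$ choose a prime $p\in(4cN,8cN]$, and form $\Lambda$ with coefficients $c_0,\dots,c_k$.

For $\tau\in(0,1)$, apply Proposition 10 to the variables $\xi_n$ with $\tau N<n\le N$, setting the others to zero. Take $K=(\tau N)^{-a}p\ge p^{1-a}$. By Borel–Cantelli, almost surely, for all coefficient tuples and all rational $\tau$,
$$\sup_{\mathbf F}\Big|\sum_{\tau N<n\le N}(\xi_n-\rho_n)\Lambda_{\mathbf F}(n)\Big|=o(N^{1-a}).$$
The supremum is over all $F_0,\dots,F_k:\mathbb Z_p\to[-1,1]$. This almost sure event does not refer to any dynamical system. Fix an outcome in it.

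Taking all $F_i=1$ and $\tau=1/2$, and summing over dyadic blocks, gives
$$\sum_{n\le N}\xi_n=(1+o(1))W_N,\qquad W_N=\sum_{n\le N}n^{-a}\asymp N^{1-a}.\tag{6}$$
Hence the terms with $n\le\tau N$ contribute $O(\tau^{1-a}N^{1-a})$. Letting $\tau\to0$, we obtain
$$\epsilon_N:=\sup_{\mathbf F}\Big|\sum_{n\le N}(\xi_n-\rho_n)\Lambda_{\mathbf F}(n)\Big|=o(W_N).$$

**Transference.** Put $Z_N=\sum_{n\le N}(\xi_n-\rho_n)\prod_{i=1}^kT^{c_in}f_i$. For $x\in X$ define
$$F_0(m)=\operatorname{sign}Z_N(T^mx)\quad(1\le m\le N),\qquad F_i(m)=f_i(T^mx)\quad(-cN<m\le(c+1)N).$$
In the noninvertible case use only $m\ge1$. These ranges inject into $\mathbb Z_p$, and we extend the functions by zero. Then
$$\sum_{m=1}^N|Z_N(T^mx)|=p\sum_{n\le N}(\xi_n-\rho_n)\Lambda_{\mathbf F}(n)\le p\,\epsilon_N .$$
Integrating gives $\|Z_N\|_1\le8c\,\epsilon_N=o(W_N)$. Since $\|Z_N\|_\infty=O(W_N)$ by (6), we also have $\|Z_N\|_2=o(W_N)$.

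**Conclusion.** By Host–Kra [HK] and Ziegler [Z], the averages $\frac1N\sum_{n\le N}\prod_iT^{c_in}f_i$ converge in $L^2$. By partial summation, the averages with weights $n^{-a}/W_N$ have the same limit.

The bound on $Z_N$ and the summability of $n^{-a}-\rho_n$ let us replace $n^{-a}$ by $\xi_n$, and then by $1_R(n)$. By (6), we may replace $W_N$ by $|R\cap[N]|$. This proves the limit formula.

By Furstenberg's multiple recurrence theorem [Fu], the ordinary averages of $\mu(B\cap T^{-n}B\cap\dots\cap T^{-kn}B)$ have positive limit whenever $\mu(B)>0$. The same now holds along $R$. Furstenberg's correspondence principle gives the assertion about progressions. ∎
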